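\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ep}{\varepsilon}
\newcommand{\lbd}{\underline{\dim}_{\mathrm B}}
\newcommand{\ubd}{\overline{\dim}_{\mathrm B}}
\newcommand{\hd}{\dim_{\mathrm H}}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Non-existence of the box dimension]{Non-existence of the box dimension for self-affine sets and bunched repellers}
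\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the conjecture that every self-affine set has a box dimension. The basic counterexample lies in $\R^3$ and is generated by one diagonal matrix. Its Hausdorff, lower box and upper box dimensions are close to $\frac74$, $\frac74+\frac1{2\omega}$ and $2$, where $\omega$ is the irrationality exponent of a translation parameter. For suitable large $d$ there are strongly separated self-affine sets in $\R^d$ with lower box dimension $o(d)$ and upper box dimension $d-o(d)$. We also show that, for every $q\in[0,\infty]\setminus\{1\}$, the $L^q$ dimension of a self-affine measure may fail to exist; for $q>1$ this happens in the plane. As an application, we obtain smooth repellers without a box dimension which are conjugate to a full shift and arbitrarily close to a conformal repeller.
\end{abstract}

\maketitle

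\section{Introduction}

The dimension theory of a conformal repeller is governed by its thermodynamic formalism. If the repeller is mixing and of class $C^{1+\alpha}$, then its Hausdorff, lower box and upper box dimensions all equal the zero of a pressure function, and the corresponding equilibrium state is the only ergodic measure of full dimension (see \cite{Bar96,Fal89,GP97}). Much work has gone into deciding which parts of this picture survive without conformality. Gatzouras and Peres \cite{GP97} conjectured that the statement about measures does. Falconer \cite{Fal94} proposed to study \emph{bunched} repellers, whose deviation from conformality is small compared with their expansion. For an open and dense set of such repellers, Mohammadpour and Varandas \cite{MV25} recently studied the equilibrium states of the potentials $t\log\|DT^n\|$, with the conjecture of Gatzouras and Peres as a motivation.

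The test cases for this programme are the self-affine sets, that is, the attractors of finite families of invertible affine contractions. They show that the Hausdorff dimension may be smaller than the box dimension \cite{Bed84,McM84}, that there may be several ergodic measures of full dimension \cite{BF11}, and that there may be none \cite{DS17}. One basic feature of the conformal theory persists in all those examples: the number of $\delta$-balls needed to cover the set has a well defined growth exponent. This is the subject of the following folklore conjecture (see \cite{BBFLX,Jur23} for discussion of the problem).

\begin{conj}\label{conj}
The lower and upper box dimensions of every self-affine set coincide.
\end{conj}

The conjecture holds for all self-similar sets, however they overlap \cite{Fal89}. It holds for almost every choice of translations when the linear parts have norm less than $1/2$ \cite{Fal88,Sol98}, and for the classical carpets and sponges \cite{Bed84,FW05,KP96,McM84}. It also holds whenever the Hausdorff dimension equals the affinity dimension. That equality was proved under non-degeneracy hypotheses by B\'ar\'any, Hochman and Rapaport \cite{BHR19} in the plane, and recently by Li, Pan and Zhang \cite{LPZ26} in $\R^d$; see \cite{LPTX26} for nonlinear surface repellers.

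In the other direction, Jurga \cite{Jur23} found a compact invariant set of a linear toral endomorphism which has no box dimension. It is coded by a subshift that is not of finite type. The box dimension may also fail to exist for infinitely generated conformal systems \cite{BR24} and for finite bi-Lipschitz systems \cite{BBFLX}. None of these constructions uses a finite family of affine maps with unrestricted compositions.

There is a parallel question for measures. Peres and Solomyak \cite{PS00} proved that the $L^q$ dimensions of any self-conformal measure exist for $0<q<\infty$. For self-affine measures, the case $q=1$ follows from Feng's theorem on exact dimensionality \cite{Fen23}. For $q\ne1$, existence is known in special classes, such as separated planar carpets \cite{FW05,Fra16}.

\smallskip
In this paper we show that Conjecture~\ref{conj} is false in $\R^3$ (Theorem~\ref{thmA}), and that in high dimension the gap between the two box dimensions can be almost the whole ambient dimension (Theorem~\ref{thmB}). We answer the question for measures in the negative for every $q\in[0,\infty]\setminus\{1\}$ (Theorem~\ref{thmC}). Finally, we show that strong separation, smoothness and bunching together do not restore the conjecture (Theorem~\ref{thmD}).

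The mechanism is elementary. Consider expansions in base $m$ with the $m^2$ digits $i+\theta j$, where $0\le i,j<m$. The first $n$ digits produce $m^{2n}$ numbers, many more than can be distinguished at scale $m^{-n}$. They can be distinguished at scale $m^{-2n}$ if $\theta$ has no unusually good rational approximation at that scale, and they collapse onto a much smaller set if it has one. For a self-similar set this makes no difference to the dimension, because such digits can be spread evenly along the expansion. We add a coordinate which contracts faster, so that only the first half of the expansion is visible in it. This rewards placing all these digits at the beginning, and the covering numbers then follow the continued fraction of $\theta$.

Two ingredients have a history. Digit sets in $\Z+\theta\Z$, and the contrast between rational and irrational $\theta$, are familiar from projections of the one-dimensional Sierpi\'nski gasket \cite{Hoc14,Ken97}. The use of different digit frequencies on different parts of an expansion is a standard feature of sponges; see in particular \cite{DS17,Kol23}.

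\smallskip
The results are stated in Section~\ref{sec:statements}. Section~\ref{sec:prel} collects the facts on entropies and continued fractions that we need. Section~\ref{sec:cover} contains the main covering estimates and the proof of Theorem~\ref{thmA}. Theorems~\ref{thmB} and~\ref{thmC} are proved in Sections~\ref{sec:B} and~\ref{sec:C}, and Section~\ref{sec:rep} deals with repellers.

\section{Statement of the main results}\label{sec:statements}

Let $\{f_i\}$ be a finite family of invertible affine contractions of $\R^d$. Its \emph{self-affine set} is the non-empty compact set $K$ with $K=\bigcup_i f_i(K)$. The family, or the set, is \emph{strongly separated} if this union is disjoint. Given a positive probability vector $(p_i)$, the associated \emph{self-affine measure} is the probability measure with $\mu=\sum_i p_i(f_i)_*\mu$.

Let $\cQ_\delta$ be the standard partition of $\R^d$ into half-open cubes of side $\delta$, and let $N_\delta(K)$ be the number of these cubes that meet $K$. The lower and upper box dimensions are
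\[
\lbd K=\liminf_{\delta\to0}\frac{\log N_\delta(K)}{\log(1/\delta)},
\qquad
\ubd K=\limsup_{\delta\to0}\frac{\log N_\delta(K)}{\log(1/\delta)}.
\]
The \emph{irrationality exponent} $\omega(\theta)\in[2,\infty]$ of an irrational number $\theta$ is the supremum of all $w$ such that $|\theta-P/Q|<Q^{-w}$ for infinitely many fractions $P/Q$. The Liouville numbers are those with $\omega(\theta)=\infty$, and we put $1/\infty=0$.

\subsection{Main results}

Fix an integer $m\ge2$ and write
\[
[m]=\{0,\dots,m-1\},\qquad \ep=\ep(m)=\frac{\log2}{\log m}.
\]
For $\theta\in(0,1)$ consider the two sets of digits
\begin{equation}\label{digits}
D^a=\{(i+\theta j,\ l,\ 0): i,j,l\in[m]\},\qquad D^b=\{(0,0,k):k\in[m]\}.
\end{equation}
Let $K_\theta\subset\R^3$ be the self-affine set of the maps
\[
v\longmapsto \diag(m^{-1},m^{-2},m^{-1})\,(v+e),\qquad e\in D^a\cup D^b .
\]

\begin{maintheorem}\label{thmA}
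Let $\theta\in(0,1)$ be irrational and let $\omega=\omega(\theta)$. Then
\begin{alignat*}{3}
\frac74&\ \le\ &&\hd K_\theta&&\ \le\ \frac74+\ep,\\
\frac74+\frac1{2\omega}&\ \le\ &&\lbd K_\theta&&\ \le\ \frac74+\frac1{2\omega}+\ep,\\
2&\ \le\ &&\ubd K_\theta&&\ \le\ 2+\ep .
\end{alignat*}
If $\theta$ is rational, then $\ubd K_\theta\le\frac74+\ep$.
\end{maintheorem}

For instance, $m=17$ and $\theta=\sum_{k\ge1}2^{-k!}$ give an explicit counterexample to Conjecture~\ref{conj}. More generally, for $m\ge17$ the box dimension of $K_\theta$ does not exist whenever $2/\omega<1-4\ep$. These parameters form a residual set, which has Hausdorff dimension $1-4\ep$ by the Jarn\'ik--Besicovitch theorem (see \cite{Fal14}). If $2<\omega<\infty$ and $m$ is large, the three dimensions of $K_\theta$ are pairwise distinct.

The gap in Theorem~\ref{thmA} is at most about $1/4$. In high dimension it can be essentially as large as the ambient space permits.

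\begin{maintheorem}\label{thmB}
For every $\eta>0$ there exist $d$ and a strongly separated self-affine set $K\subset\R^d$, with diagonal linear parts, such that
\[
\lbd K<\eta d\qquad\text{and}\qquad\ubd K>(1-\eta)d .
\]
\end{maintheorem}

For a compactly supported probability measure $\mu$ and $q\in[0,\infty)\setminus\{1\}$, the lower and upper \emph{$L^q$ dimensions} $\underline D_q(\mu)$ and $\overline D_q(\mu)$ are the lower and upper limits, as $\delta\to0$, of
\[
\frac{\log\sum_{C}\mu(C)^q}{(q-1)\log\delta},
\]
where the sum runs over the cubes $C\in\cQ_\delta$ of positive measure. For $q=\infty$ one uses $\log\max_C\mu(C)/\log\delta$ instead. The case $q=0$ gives the box dimensions of the support, and $q=2$ gives the correlation dimensions.

\begin{maintheorem}\label{thmC}
Let $0<\eta<1$.
\begin{enumerate}
\item There is a self-affine measure $\mu$ on $\R^2$ with $\underline D_q(\mu)<\overline D_q(\mu)$ for every $q\in[1+\eta,\infty]$.
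\item There is a self-affine measure $\mu$ on $\R^3$ with $\underline D_q(\mu)<\overline D_q(\mu)$ for every $q\in[0,1-\eta]$.
\end{enumerate}
\end{maintheorem}

By \cite{Fen23} the value $q=1$ has to be excluded, and by \cite{PS00} the plane in item (1) cannot be replaced by the line.

\subsection{Applications to hyperbolic repellers}

A compact invariant set $\Lambda$ of a smooth map $T$ is a \emph{repeller} if $\|DT(x)^{-1}\|<1$ on $\Lambda$ in some Riemannian metric, and $\Lambda$ contains every forward orbit that stays close enough to it. As in \cite{MV25}, it is called \emph{$\alpha$-bunched} if
\[
\|DT(x)^{-1}\|^{1+\alpha}\,\|DT(x)\|<1\qquad\text{for all }x\in\Lambda .
\]
The smaller $\alpha>0$ is, the closer $T$ must be to a conformal map.

A strongly separated self-affine set $K$ is a repeller, conjugate to a full shift, for any $C^\infty$ map that equals $f_i^{-1}$ near each $f_i(K)$. Indeed, let $V$ be the $r$-neighborhood of $K$, with $r$ small. A point whose orbit stays in $\bigcup_if_i(V)$ lies in a set $f_{i_1}\circ\dots\circ f_{i_n}(V)$ for every $n$, and hence in $K$. We call such a set an \emph{affine repeller}.

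\begin{maintheorem}\label{thmD}
The following hold.
\begin{enumerate}
\item There is a family of affine repellers $\Lambda_\beta\subset\R^4$, $\beta\in[1,2)$, whose defining maps depend analytically on $\beta$, such that $\Lambda_1$ is conformal and
\[
\lbd\Lambda_\beta<\ubd\Lambda_\beta\qquad\text{for every }\beta\in(1,2).
\]
Given $\alpha>0$, the repeller $\Lambda_\beta$ is $\alpha$-bunched for all $\beta$ close to $1$.
\item For every $\alpha>0$ there is a $C^\infty$ expanding map of $\T^4$ with an $\alpha$-bunched repeller which is conjugate to a full shift and has no box dimension.
\item For all $\alpha>0$ and $0<\eta<1$, the conclusions of items \textup{(1)} and \textup{(2)} of Theorem~\ref{thmC} hold for Bernoulli measures on $\alpha$-bunched affine repellers in $\R^3$ and $\R^4$, respectively.
\end{enumerate}
\end{maintheorem}

The derivative cocycles of these repellers are constant, so they are not $1$-typical in the sense used in \cite{MV25}. Theorem~\ref{thmD} shows that some hypothesis beyond bunching is needed even for the box dimension to be defined. Our constructions leave two low-dimensional cases open.

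\medskip
\noindent{\bf Question.} Does the box dimension exist for every self-affine set in $\R^2$? Does it exist for every strongly separated self-affine set in $\R^3$?

\section{Preliminaries}\label{sec:prel}

From now on $\log$ denotes the logarithm in base $m$. The letters $c,C$ stand for positive constants which may depend on the system, but not on the scale.

\subsection{Grids and entropies}

For a compactly supported probability measure $\mu$ and a partition $\cP$ into boxes, let
\[
H_q(\mu,\cP)=\frac1{1-q}\log\sum_{E\in\cP,\ \mu(E)>0}\mu(E)^q,
\qquad
H_\infty(\mu,\cP)=-\log\max_{E\in\cP}\mu(E)
\]
be the R\'enyi entropies. The entropy $H_q(p)$ of a probability vector is defined in the same way. We use three elementary properties.
\begin{enumerate}
\item[(E1)] $H_q(\mu,\cP)$ is non-increasing in $q$.
\item[(E2)] Suppose that, on the support of $\mu$, each atom of $\cP$ meets at most $C$ atoms of $\cP'$, and vice versa. Then $|H_q(\mu,\cP)-H_q(\mu,\cP')|\le\log C$.
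\item[(E3)] Suppose that $\mu\ge m^{-t}\nu$, where $\nu$ is a probability measure. Then
\begin{align*}
H_q(\mu,\cP)&\ge H_q(\nu,\cP)-\tfrac{q}{1-q}\,t&&\text{if }q<1,\\
H_q(\mu,\cP)&\le H_q(\nu,\cP)+\tfrac{q}{q-1}\,t&&\text{if }q>1,
\end{align*}
where $q/(q-1)$ is read as $1$ for $q=\infty$.
\end{enumerate}
Property (E2) follows by comparing both partitions with $\cP\vee\cP'$. It implies that the lower and upper limits defining the dimensions may be taken along any geometric sequence of scales.

We work with a parameter $\beta\in[1,2]$. In $\R^3$, with coordinates $(x,y,z)$, put
\[
A_\beta=\diag(m^{-1},m^{-\beta},m^{-1}),
\]
and let $\cR_n$ be the grid of half-open boxes, called \emph{cells}, with sides $m^{-2n}\times m^{-\beta n}\times m^{-2n}$. In $\R^2$ we use the same notation with the coordinate $z$ omitted. Thus $\cR_n$ resolves $2n$ digits in the coordinates $x$ and $z$, but only $n$ digits in the coordinate $y$. For $\beta=2$ the cells are cubes of side $m^{-2n}$.

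\subsection{Digit expansions}

Let $B>1$ be real. Two distinct strings of integers $l_1,\dots,l_n\in[0,B-1]$ give sums $\sum_{s\le n}l_sB^{-s}$ at distance at least $B^{-n}$, and any tail $\sum_{s>n}l_sB^{-s}$ lies in $[0,B^{-n}]$. We apply this to the coordinates $y$ and $z$ without further comment.

For the coordinate $x$, let $i_s,j_s\in[m]$. Then
\begin{equation}\label{xsum}
\sum_{s\le n}(i_s+\theta j_s)m^{-s}=m^{-n}(I+\theta J),
\qquad
0\le\sum_{s>n}(i_s+\theta j_s)m^{-s}\le2m^{-n},
\end{equation}
where $I,J\in[m^n]$ are the integers with base $m$ digits $i_1\dots i_n$ and $j_1\dots j_n$. We write
\[
X_n=\{m^{-n}(I+\theta J):I,J\in[m^n]\}.
\]

\subsection{Continued fractions}

Let $\theta\in(0,1)$ be irrational, with convergents $P_k/Q_k$. We recall (see \cite{Khi64}) that
\begin{equation}\label{cf}
\frac1{2Q_{k+1}}<|Q_k\theta-P_k|<\frac1{Q_{k+1}},
\end{equation}
and that $\operatorname{dist}(J\theta,\Z)\ge|Q_k\theta-P_k|$ for all integers $J$ with $0<|J|<Q_{k+1}$. Moreover,
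\begin{equation}\label{omega}
\omega=\limsup_{k\to\infty}\frac{-\log|\theta-P_k/Q_k|}{\log Q_k}=1+\limsup_{k\to\infty}\frac{\log Q_{k+1}}{\log Q_k}.
\end{equation}

The next two lemmas describe the two kinds of scales that we play against each other. Call $n\ge1$ \emph{separating} if distinct pairs $(I,J)\in[m^n]^2$ give points of $X_n$ at distance at least $m^{-2n}/(2m)$.

\begin{lem}\label{lem:sep}
If $\theta$ is irrational, there are infinitely many separating integers.
\end{lem}

\begin{proof}
For large $k$, choose $n$ with $m^n\le Q_{k+1}<m^{n+1}$. If $J\ne J'$ belong to $[m^n]$, then $\operatorname{dist}((J-J')\theta,\Z)>1/(2Q_{k+1})>m^{-n}/(2m)$. If $J=J'$ and $I\ne I'$, then $|I-I'|\ge1$.
\end{proof}

Call a pair of positive integers $(n,Q)$ \emph{resonant} if $|\theta-P/Q|\le m^{-2n}$ for some integer $0\le P\le Q$.

\begin{lem}\label{lem:res}
If $(n,Q)$ is resonant, then $X_n$ lies within distance $m^{-2n}$ of a set with at most $3Qm^n$ elements. If $\theta$ is irrational, there is a sequence of resonant pairs along which $n\to\infty$ and $\frac1n\log Q\to2/\omega$.
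\end{lem}

\begin{proof}
The number $m^{-n}(I+\theta J)$ is within $|\theta-P/Q|$ of $m^{-n}(I+JP/Q)$, which belongs to $(Qm^n)^{-1}\Z\cap[0,2]$. For the second claim, take $Q=Q_k$ and $n=\lfloor-\frac12\log|\theta-P_k/Q_k|\rfloor$ along a subsequence that realizes the first upper limit in \eqref{omega}.
\end{proof}

\section{Covering numbers}\label{sec:cover}

In this section we prove Theorem~\ref{thmA}. For later use we allow any $\beta\in[1,2]$ in the covering estimates. Let
\[
K=\Big\{\sum_{s\ge1}A_\beta^s\,e_s:\ e_s\in D^a\cup D^b\Big\},
\]
so that $K=K_\theta$ when $\beta=2$. For $E\subset\R^3$, let $M_n(E)$ be the number of cells of $\cR_n$ that meet $E$.

\subsection{Upper bounds}

Given $S\subset\{1,\dots,2n\}$, let $K_{n,S}$ be the set of points of $K$ having an expansion with $e_s\in D^a$ for $s\in S$, and $e_s\in D^b$ for the remaining $s\le2n$. These $4^n=m^{2\ep n}$ sets cover $K$. Put
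\[
s_1=\#(S\cap[1,n]),\qquad s_2=\#(S\cap(n,2n]).
\]

\begin{lem}\label{lem:pattern}
We have
\begin{equation}\label{pat1}
M_n(K_{n,S})\le C\,m^{2n-s_2}\min\{m^{2n},\ m^{2s_1+2s_2}\}.
\end{equation}
If $(n,Q)$ is resonant, then also
\begin{equation}\label{pat2}
M_n(K_{n,S})\le C\,m^{2n-s_2}\min\{m^{2n},\ Q\,m^{n+2s_2}\}.
\end{equation}
\end{lem}

\begin{proof}
We cover the three coordinate projections of $K_{n,S}$ separately. The coordinate $y$ is determined up to $m^{-\beta n}$ by the digits $l_s$ with $s\in S\cap[1,n]$, for which there are $m^{s_1}$ choices. The coordinate $z$ is determined up to $m^{-2n}$ by the digits $k_s$ with $s\le2n$ and $s\notin S$, for which there are $m^{2n-s_1-s_2}$ choices. Together they account for the factor $m^{2n-s_2}$.

The coordinate $x$ lies in $[0,2]$, which meets at most $Cm^{2n}$ grid intervals. By \eqref{xsum}, it is determined up to $2m^{-2n}$ by the pairs $(i_s,j_s)$ with $s\in S$, for which there are $m^{2s_1+2s_2}$ choices. This proves \eqref{pat1}. In the resonant case, Lemma~\ref{lem:res} shows that the sum over $s\le n$ takes at most $3Qm^n$ values up to an error $m^{-2n}$. The sum over $n<s\le2n$ takes at most $m^{2s_2}$ values. This proves \eqref{pat2}.
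\end{proof}

\begin{prop}\label{prop:upper}
For every $n$ we have $M_n(K)\le Cm^{(4+2\ep)n}$. If $(n,Q)$ is resonant, then
\[
M_n(K)\le C\,Q^{1/2}\,m^{(7/2+2\ep)n}.
\]
\end{prop}

\begin{proof}
By \eqref{pat1}, $M_n(K_{n,S})\le Cm^{4n}$. In the resonant case, we bound the minimum in \eqref{pat2} by the geometric mean $Q^{1/2}m^{3n/2+s_2}$ and obtain $M_n(K_{n,S})\le CQ^{1/2}m^{7n/2}$. Now sum over $S$.
\end{proof}

\subsection{Lower bounds}

In this subsection $\theta$ is irrational. Since $0$ is a digit, every finite sum $\sum_{s\le 2n}A_\beta^se_s$ belongs to $K$.

\begin{prop}\label{prop:sep}
Let $n$ be separating. Any translate of a cell of $\cR_n$ contains the point $\sum_{s\le2n}A_\beta^se_s$ for at most $2m$ of the $m^{4n}$ words $(e_s)\in(D^a)^n\times(D^b)^n$. In particular, $M_n(K)\ge m^{4n}/(2m)$.
\end{prop}

\begin{proof}
The point in question is
\[
\Big(m^{-n}(I+\theta J),\ \sum_{s\le n}l_sm^{-\beta s},\ \sum_{n<s\le2n}k_sm^{-s}\Big).
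\]
The translated cell determines the digits $l_s$ and $k_s$, and it leaves at most $2m$ possibilities for $(I,J)$.
\end{proof}

Propositions~\ref{prop:upper} and~\ref{prop:sep} already disprove Conjecture~\ref{conj}. To locate the lower box dimension we also need a lower bound at every scale, and for this we use short blocks of digits.

Fix a separating integer $L$. Keeping every $6m$-th point of $X_L$, we obtain a $3m^{-2L}$-separated set $\Xi\subset X_L$ with $\#\Xi\ge m^{2L}/(6m)$. A \emph{block} is a word in $(D^a)^L\times(D^b)^L$ whose sum in the coordinate $x$ belongs to $\Xi$. A concatenation of $r$ blocks has $x$-coordinate
\begin{equation}\label{blocks}
\sum_{u=1}^r m^{-2L(u-1)}\xi_u\in[0,2],\qquad \xi_u\in\Xi .
\end{equation}
Distinct strings $(\xi_u)$ give numbers \eqref{blocks} at distance at least $m^{-2Lr}$. Indeed, if they first differ at index $u$, that index contributes at least $3m^{-2Lu}$ to the difference, while the later indices contribute at most $2m^{-2Lu}$ by \eqref{xsum}.

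\begin{prop}\label{prop:all}
We have $\displaystyle\liminf_{n\to\infty}\frac1n\log M_n(K)\ge\frac72+\frac1\omega$.
\end{prop}

\begin{proof}
Given a large $n$, choose $k$ with $Q_k\le m^n<Q_{k+1}$. Write $P/Q=P_k/Q_k$ and
\[
\rho=|\theta-P/Q|,\qquad \zeta=\max\{m^n\rho,\ m^{-n}\},\qquad G=\frac1{Q\zeta}.
\]
By \eqref{cf} we have $\zeta\le1/Q$, so $G\ge1$. The numbers $I+\theta J$ lie within $\zeta$ of $Q^{-1}\Z$. We shall use blocks to fill the scales between $1/Q$ and $\zeta$.

Let $h=\lceil\log Q\rceil\le n$. Let $r$ be the largest non-negative integer with $h+2Lr\le\log(1/\zeta)$, and put $r=0$ if there is none. Then
\begin{equation}\label{rbound}
h+2Lr\le n,\qquad 2Lr\ge\log G-2L-1 .
\end{equation}
Consider the words of length $2n$ built as follows. The positions $1,\dots,n$ carry arbitrary digits of $D^a$. The positions $n+h+1,\dots,n+h+2Lr$ carry $r$ blocks in which all the digits $l$ vanish. The other positions carry arbitrary digits of $D^b$. The resulting points form a product set $X\times Y\times Z\subset K$. Here $Y$ meets $m^n$ grid intervals, $Z$ meets $m^{n-Lr}$ grid intervals, and
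\[
X=\{m^{-n}(I+\theta J+f):\ I,J\in[m^n],\ f\in F\},
\]
where, by \eqref{blocks}, $F\subset[0,2/Q]$ is a $\zeta$-separated set with $(\#\Xi)^r$ elements.

\smallskip
\noindent{\bf Claim.} \emph{An interval of length $m^{-n}$ contains $I+\theta J+f$ for at most $CG$ triples $(I,J,f)$.}
\smallskip

Write $I+\theta J=\lambda\pm J\rho$, where $\lambda=I+JP/Q\in Q^{-1}\Z$ and the sign is fixed. The quantities $J\rho$, $f$ and $m^{-n}$ all lie in $[0,2/Q]$, so there are boundedly many choices of $\lambda$. Given $\lambda$, the number $f$ lies in an interval of length at most $2\zeta$, which leaves at most three choices. Given $\lambda$ and $f$, the integer $J$ lies in an interval of length $\min\{m^n,m^{-n}/\rho\}=1/\zeta$. Its class modulo $Q$ is determined by $\lambda$, because $P$ and $Q$ are coprime. This leaves at most $1+G\le2G$ choices. Finally, $\lambda$ and $J$ determine $I$. The claim is proved.

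\smallskip
By the claim and \eqref{rbound},
\begin{equation}\label{lowerG}
M_n(K)\ge \frac{m^{2n}(\#\Xi)^r}{CG}\,m^{2n-Lr}
\ge\frac{m^{4n+Lr}}{CG\,(6m)^{r}}
\ge c_L\,m^{4n}\,G^{-1/2}\,(6m)^{-n/L},
\end{equation}
where $c_L>0$ depends on $L$ but not on $n$.

It remains to bound $G$. The definition of $\zeta$ and \eqref{cf} give
\[
G\le m^n/Q\qquad\text{and}\qquad G\le2Q_{k+1}m^{-n}.
\]
If $\omega<w<\infty$, then $Q_{k+1}\le Q^{w-1}$ for large $n$ by \eqref{omega}, and so
\[
G^{w}\le(m^n/Q)^{w-1}\cdot2Q^{w-1}m^{-n}=2m^{(w-2)n}.
\]
Hence $\limsup\frac1n\log G\le1-2/\omega$. The same bound holds for $\omega=\infty$, since $G\le m^n$. Substituting in \eqref{lowerG}, we find
\[
\liminf_{n\to\infty}\frac1n\log M_n(K)\ge\frac72+\frac1\omega-\frac{\log(6m)}L .
\]
By Lemma~\ref{lem:sep}, we may let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Take $\beta=2$. The box dimensions of $K_\theta$ are the lower and upper limits of $\frac1{2n}\log M_n(K)$. Let $\theta$ be irrational. The bounds on $\ubd K_\theta$ follow from Lemma~\ref{lem:sep} and Propositions~\ref{prop:upper} and~\ref{prop:sep}. The bounds on $\lbd K_\theta$ follow from Lemma~\ref{lem:res} and Propositions~\ref{prop:upper} and~\ref{prop:all}. If instead $\theta=P/Q$, then $(n,Q)$ is resonant for every $n$, and Proposition~\ref{prop:upper} gives $\ubd K_\theta\le\frac74+\ep$.

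For the upper bound on the Hausdorff dimension we use a device from \cite{McM84}. Fix $\eta>0$ and a point of $K$. Choose an expansion of it, and let $\phi(n)\in[0,1]$ be the proportion of its first $n$ digits that lie in $D^a$. As $\phi$ is bounded, the inequality $\phi(2n)<\phi(n)-\eta/2$ cannot hold for all large $n$. Hence, for infinitely many $n$, the point lies in a set $K_{n,S}$ with $s_1-s_2\le\eta n$. For such $S$, we apply $\min\{u,v\}\le u^{3/4}v^{1/4}$ in \eqref{pat1} and get
\[
M_n(K_{n,S})\le Cm^{7n/2+(s_1-s_2)/2}\le Cm^{(7+\eta)n/2}.
\]
Therefore, for every $n_0$, the set $K$ has a cover that uses at most $Cm^{(7/2+\eta/2+2\ep)n}$ cubes of side $m^{-2n}$ for each $n\ge n_0$. It follows that $\hd K_\theta\le\frac74+\ep+\frac\eta4$, and $\eta$ is arbitrary.

For the lower bound, consider all infinite concatenations of blocks. They form a product of three self-similar subsets of the line, each satisfying the open set condition. These have $\#\Xi$, $m^L$ and $m^L$ maps, with ratios $m^{-2L}$, $m^{-4L}$ and $m^{-2L}$, respectively. The Hausdorff dimension of a product is at least the sum of the dimensions of its factors \cite{Fal14}, so
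\[
\hd K_\theta\ge\Big(1-\frac{\log(6m)}{2L}\Big)+\frac14+\frac12 .
\]
Letting $L\to\infty$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{sec:B}

We amplify the previous construction by using many parameters and many groups of coordinates. Each group has its own digits, and the digits of a later group contract all earlier groups very strongly. This forces the groups to be served one after another.

\subsection{The system}

Fix an integer $k\ge2$ and put
\[
m=R=k^2,\qquad U=k^3,\qquad d=R^2,\qquad E=d^2U .
\]
For $\theta=(\theta_1,\dots,\theta_{U-1})\in[0,1]^{U-1}$ and $\theta_0=1$, let
\[
\Delta=\Big\{\sum_{r=0}^{U-1}i_r\theta_r:\ i_r\in[m]\Big\}\subset[0,U(m-1)].
\]
Divide the coordinates $v\in\{1,\dots,d\}$ into $R$ groups of size $R$, the group of $v$ being $g(v)=\lceil v/R\rceil$. For $1\le g\le R$ define
\[
\chi(g,v)=\begin{cases}1&\text{if }g\le g(v),\\ E^{\,d+1-v}&\text{if }g>g(v),\end{cases}
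\qquad
B_g=\diag\big(m^{-\chi(g,1)},\dots,m^{-\chi(g,d)}\big).
\]
Note that $\chi(g,v)$ is non-increasing in $v$. The maps of \emph{type} $g$ are $x\mapsto B_g(x+e)$, where $e_v\in\Delta$ if $g(v)=g$, and $e_v=0$ otherwise. Let $K\subset\R^d$ be the self-affine set of the maps of all types. The point of $K$ with types $(g_s)$ and digits $(e_s)$ has coordinates
\begin{equation}\label{xv}
x_v=\sum_{s\ge1}m^{-\sigma_v(s)}e_{s,v},\qquad\text{where}\quad\sigma_v(s)=\chi(g_1,v)+\dots+\chi(g_s,v).
\end{equation}

\begin{lem}\label{lem:baire}
There exists $\theta$ with the following two properties.
\begin{enumerate}
\item[(i)] For infinitely many $n$, we have $|\sum_rI_r\theta_r|>m^{-Un}$ for all non-zero integer vectors $(I_0,\dots,I_{U-1})$ with $|I_r|<m^n$.
\item[(ii)] For infinitely many $N$, there is a rational point $\theta'\in[0,1]^{U-1}$, with common denominator $Q\le N$, such that $\|\theta-\theta'\|_\infty<m^{-N}$.
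\end{enumerate}
\end{lem}

\begin{proof}
For fixed $n$ or $N$, both conditions are open. Given $(I_1,\dots,I_{U-1})\ne0$, the set where $\sum_{r\ge1}I_r\theta_r$ is within $m^{-Un}$ of an integer has measure $2m^{-Un}$. So the condition in (i) fails on a set of measure at most $2^Um^{-n}$. The condition in (ii) holds at any given rational point for all large $N$. Thus each of the two properties defines a dense $G_\delta$ set.
\end{proof}

Fix such a $\theta$.

\subsection{The upper box dimension}

Let $n$ be as in (i). Use type $1$ in the first $n$ positions, type $2$ in the next $n$ positions, and so on up to type $R$. Take all subsequent digits equal to zero. By \eqref{xv}, a coordinate $v$ in group $g$ then has the form
\[
x_v=m^{-gn}\sum_{r}I_r\theta_r,\qquad I_r\in[m^n],
\]
and the integers $I_r$ can be chosen independently for different $v$. By (i), we obtain $m^{Und}$ points of $K$ at mutual distance at least $m^{-(R+U)n}$. Hence
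\begin{equation}\label{Bup}
\ubd K\ge\frac{Ud}{U+R}=\frac{k}{k+1}\,d .
\end{equation}

\subsection{The lower box dimension}

Let $N$, $\theta'$ and $Q$ be as in (ii). Fix the types $g_1,\dots,g_N$; there are $m^N$ ways to do so. Put $\sigma_v(0)=0$, and let $\tau_v$ be the largest $s\le N$ with $\sigma_v(s)\le N$. With $\tau_0=0$, the monotonicity of $\chi$ gives $\tau_0\le\tau_1\le\dots\le\tau_d\le N$. Let $W_u=(\tau_{u-1},\tau_u]\cap\Z$, so that $\sum_u\#W_u\le N$.

In \eqref{xv}, discard the terms with $s>\tau_v$ and replace $\theta$ by $\theta'$ in the remaining digits. This changes $x_v$ by at most $2Um^{-N}$. Denoting the new digits by $e'_{s,v}$, the new coordinate is
\[
\sum_{u\le v}x_{u,v},\qquad\text{where}\quad x_{u,v}=\sum_{s\in W_u}m^{-\sigma_v(s)}e'_{s,v}.
\]
We bound the number of values that each $x_{u,v}$ can take.

\smallskip
\noindent\emph{Case 1: $u=v$.} There are at most $m^{U\#W_u}$ values, since each digit has at most $m^U$.

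\smallskip
\noindent\emph{Case 2: $g(u)<g(v)$.} The digit $e'_{s,v}$ vanishes unless $g_s=g(v)$, and in that case $\chi(g_s,u)\ge E$. Since $\sigma_u(\tau_u)\le N$, there are at most $N/E$ such positions in $W_u$. This gives at most $m^{UN/E}$ values.

\smallskip
\noindent\emph{Case 3: $u<v$ and $g(u)=g(v)$.} Here $\chi(g,v)\le1+\chi(g,u)/E$ for every $g$. Hence
\[
\sigma_v(\tau_u)-\sigma_v(\tau_{u-1})\le\#W_u+N/E .
\]
The number $x_{u,v}$ is an integer multiple of $Q^{-1}m^{-\sigma_v(\tau_u)}$ and lies in $[0,Um^{-\sigma_v(\tau_{u-1})}]$. This gives at most $2UQ\,m^{\#W_u+N/E}$ values.

\smallskip
For each $u$, Case 3 occurs for at most $R-1$ indices $v$. We multiply the bounds over all pairs $u\le v$ and sum over the types. As $d^2U/E=1$ and $Q\le N$, the result is
\[
N_{m^{-N}}(K)\le C\,m^N\cdot m^{UN}\cdot m^{(R-1)N}\cdot m^{N}\cdot(2UN)^{d^2}.
\]
Consequently
\begin{equation}\label{Blow}
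\lbd K\le U+R+1\le\frac2k\,d .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmB}]
It only remains to arrange strong separation. Enumerate the maps above as $f_0,\dots,f_{\ell-1}$ and extend them to $\R^{d+1}$ by
\[
(x,w)\longmapsto\Big(f_i(x),\ \frac{w+2i}{2\ell}\Big).
\]
The new self-affine set $K'$ is strongly separated by its last coordinate. It projects onto $K$ and is contained in $K\times[0,1]$. By \eqref{Bup} and \eqref{Blow}, $\ubd K'\ge kd/(k+1)$ and $\lbd K'\le2d/k+1$. Since $d=k^4$, the theorem follows by taking $k$ large.
\end{proof}

\section{Proof of Theorem \ref{thmC}}\label{sec:C}

In the rest of the paper $\theta\in(0,1)$ is a Liouville number and $m\ge6$ is a multiple of $3$. Let $\beta\in[1,2]$. We restrict the digits to multiples of $3$, which will give strong separation in Section~\ref{sec:rep}. Put $[m]'=[m]\cap3\Z$, a set with $m/3$ elements.

We consider two systems of maps $v\mapsto A_\beta(v+e)$, with $e\in\mathcal D^a\cup\mathcal D^b$. The \emph{spatial system} has
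\[
\mathcal D^a=\{(i+\theta j,l,0):i,j,l\in[m]'\},\qquad \mathcal D^b=\{(0,0,k):k\in[m]'\}.
\]
The \emph{planar system} has
\[
\mathcal D^a=\{(i+\theta j,0):i,j\in[m]'\},\qquad \mathcal D^b=\{(0,l):l\in3\Z,\ 3\le l\le m^\beta-1\}.
\]
In either case, let $p^a$ and $p^b$ be the uniform distributions on $\mathcal D^a$ and $\mathcal D^b$, and let $p=\frac12(p^a+p^b)$. The self-affine measure $\mu$ with weights $p$ is the law of $\sum_{s\ge1}A_\beta^se_s$, where the $e_s$ are independent with law $p$. Put
\[
\underline h_q=\liminf_{n\to\infty}\frac1nH_q(\mu,\cR_n),\qquad
\overline h_q=\limsup_{n\to\infty}\frac1nH_q(\mu,\cR_n).
\]
Let $\nu_n$ be the law of the same sum when the independent digits have law $p^a$ for $s\le n$, law $p^b$ for $n<s\le2n$, and law $p$ for $s>2n$. Then
\begin{equation}\label{dom}
\mu\ge4^{-n}\nu_n=m^{-2\ep n}\nu_n .
\end{equation}

\begin{prop}\label{prop:qsmall}
For the spatial system and $0\le q<1$,
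\[
\underline h_q\le\frac72+2\ep,\qquad \overline h_q\ge4-4\log3-\frac{2\ep q}{1-q}.
\]
\end{prop}

\begin{proof}
The measure $\mu$ is supported on the set $K$ of Section~\ref{sec:cover}, so (E1) gives $H_q(\mu,\cR_n)\le\log M_n(K)$. The first inequality follows from Proposition~\ref{prop:upper} and Lemma~\ref{lem:res}.

Now let $n$ be separating. Under $\nu_n$, the first $2n$ digits are uniformly distributed on $(m/3)^{4n}$ of the words in Proposition~\ref{prop:sep}. Conditioning on the later digits, we see that each cell of $\cR_n$ has $\nu_n$-measure at most $2m\,(m/3)^{-4n}$. Hence
\[
H_q(\nu_n,\cR_n)\ge H_\infty(\nu_n,\cR_n)\ge(4-4\log3)n-C .
\]
The second inequality follows from \eqref{dom} and (E3).
\end{proof}

\begin{prop}\label{prop:qlarge}
For the planar system and $1<q\le\infty$,
\[
\underline h_q\le1+\frac{2\ep q}{q-1},\qquad \overline h_q\ge\beta-\log5 .
\]
\end{prop}

\begin{proof}
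On the support of $\nu_n$ we have $0\le y\le m^{-\beta n}$, and $x$ is within $2m^{-2n}$ of $X_n$. If $(n,Q)$ is resonant, Lemma~\ref{lem:res} shows that this support meets at most $CQm^n$ cells. By (E1), (E3) and \eqref{dom},
\[
H_q(\mu,\cR_n)\le n+\log Q+\frac{2\ep q}{q-1}\,n+C .
\]
Along the sequence in Lemma~\ref{lem:res} we have $\frac1n\log Q\to0$, which gives the first inequality.

Both $\mathcal D^a$ and $\mathcal D^b$ have at least $m^\beta/9$ elements, and they are disjoint. So every digit has weight at most $5m^{-\beta}$. A word of length $n$ is determined by the pair $(I,J)$ in \eqref{xsum} together with its string of $y$-digits. If $n$ is separating, it follows that a translate of a cell of $\cR_n$ contains $\sum_{s\le n}A_\beta^se_s$ for at most $2m$ words. Conditioning on the digits with $s>n$, we find that every cell has $\mu$-measure at most $2m(5m^{-\beta})^n$. Since $H_q\ge H_\infty$, the second inequality follows.
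\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Recall that logarithms are in base $m$, so that $\ep$, $\log3$ and $\log5$ tend to $0$ as $m\to\infty$. Fix $\eta$ and $\beta\in(1,2]$. For all large $m$, the two propositions give
\begin{equation}\label{osc}
\underline h_q<\overline h_q\qquad
\begin{cases}
\text{for }q\in[1+\eta,\infty]&\text{in the planar system},\\
\text{for }q\in[0,1-\eta]&\text{in the spatial system}.
\end{cases}
\end{equation}
When $\beta=2$ we have $\cR_n=\cQ_{m^{-2n}}$, and hence $\underline D_q(\mu)=\underline h_q/2$ and $\overline D_q(\mu)=\overline h_q/2$.
\end{proof}

\section{Hyperbolic repellers}\label{sec:rep}

In this section we prove Theorem~\ref{thmD}. We add a coordinate $w$ which records the digit $j$. Its contraction rate is chosen so that small cubes, viewed inside a cylinder of the right depth, have the shape of the cells of $\cR_n$.

For $\beta\in[1,2)$ put
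\[
\gamma=\frac{\beta}{2-\beta},\qquad\kappa=\frac{\beta-1}{2-\beta}.
\]
Then $1\le\beta\le\gamma$, and
\begin{equation}\label{rates}
\gamma-1=2\kappa,\qquad\gamma-\beta=\beta\kappa .
\end{equation}
Take either of the systems of Section~\ref{sec:C}, acting on $\R^d$ with $d=2$ or $3$. Let $\tilde A_\beta=A_\beta\oplus m^{-\gamma}$. Extend each digit $e\in\mathcal D^a$ to $\tilde e=(e,j)$, and each digit $e\in\mathcal D^b$ to $\tilde e=(e,0)$. Let
\[
f_e(v)=\tilde A_\beta(v+\tilde e),\qquad v\in\R^{d+1}.
\]
Denote by $\Lambda_\beta$ the self-affine set of these maps, and by $\tilde\mu$ their self-affine measure with weights $p$. The projection of $\tilde\mu$ to $\R^d$ is $\mu$.

Each $f_e$ maps the cube $\mathbb B=[0,2]^{d+1}$ into itself. Any two distinct extended digits differ by at least $3$ in some coordinate: either their last coordinates differ, or their difference lies in $3\Z^{d+1}$. Hence the boxes $f_e(\mathbb B)$ are disjoint, and $\Lambda_\beta$ is an affine repeller. The expanding map has derivative $\tilde A_\beta^{-1}$, whose singular values range from $m$ to $m^\gamma$. Therefore
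\begin{equation}\label{bunch}
\Lambda_\beta\text{ is $\alpha$-bunched whenever }\gamma<1+\alpha .
\end{equation}

\begin{lem}\label{lem:lift}
For $\beta\in(1,2)$ and $q\in[0,\infty]\setminus\{1\}$,
\[
\underline D_q(\tilde\mu)=\frac{H_q(p)+\kappa\,\underline h_q}{\gamma},\qquad
\overline D_q(\tilde\mu)=\frac{H_q(p)+\kappa\,\overline h_q}{\gamma}.
\]
\end{lem}

\begin{proof}
Let $\delta=m^{-\gamma N}$ and $n=\lfloor\kappa N\rfloor$. For a word $\mathbf e=e_1\dots e_N$, write $f_{\mathbf e}=f_{e_1}\circ\dots\circ f_{e_N}$ and $p_{\mathbf e}=p_{e_1}\cdots p_{e_N}$. Then
\[
\tilde\mu=\sum_{\mathbf e}p_{\mathbf e}\,(f_{\mathbf e})_*\tilde\mu .
\]
If two words first differ at position $s$, the corresponding boxes $f_{\mathbf e}(\mathbb B)$ are at distance at least $m^{-\gamma s}\ge\delta$ in some coordinate. So each cube of $\cQ_\delta$ meets at most one of them.

The partition $f_{\mathbf e}^{-1}\cQ_\delta$ is a translated grid. By \eqref{rates}, its boxes have side $m^{-2\kappa N}$ in the directions $x$ and $z$, side $m^{-\beta\kappa N}$ in the direction $y$, and side $1$ in the direction $w$. Since $\tilde\mu$ is supported in $\mathbb B$, property (E2) gives
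\[
H_q(\tilde\mu,f_{\mathbf e}^{-1}\cQ_\delta)=H_q(\mu,\cR_n)+O(1),
\]
uniformly in $\mathbf e$ and $N$. Summing the $q$-th powers of the masses over all words, or taking the maximum if $q=\infty$, we obtain
\[
H_q(\tilde\mu,\cQ_\delta)=N H_q(p)+H_q(\mu,\cR_n)+O(1).
\]
Now divide by $\log(1/\delta)=\gamma N$. The integers $\lfloor\kappa N\rfloor$ have bounded gaps, so by (E2) the lower and upper limits of $\frac1nH_q(\mu,\cR_n)$ along them are $\underline h_q$ and $\overline h_q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
For item (1), take the spatial system with $m\ge3^{12}$ a power of $3$. The digits do not depend on $\beta$, the matrix $\tilde A_\beta$ is analytic in $\beta$, and $\tilde A_1=m^{-1}\mathrm{Id}$. The support of $\tilde\mu$ is $\Lambda_\beta$. By Lemma~\ref{lem:lift} and Proposition~\ref{prop:qsmall} with $q=0$, for $\beta\in(1,2)$ we have
\[
\ubd\Lambda_\beta-\lbd\Lambda_\beta=\frac\kappa\gamma\,(\overline h_0-\underline h_0)\ge\frac{\beta-1}{\beta}\Big(\frac12-\log324\Big).
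\]
This is positive because $m^{1/2}\ge729$. The assertion about bunching follows from \eqref{bunch}, since $\gamma\to1$ as $\beta\to1$.

For item (2), choose a rational $\beta\in(1,2)$ with $\gamma<1+\alpha$. Then choose the power $m\ge3^{12}$ of $3$ so that $m^\beta$ and $m^\gamma$ are integers. The intervals $m^{-\gamma}[j,j+2]$, $j\in[m]'$, are disjoint in $\T=\R/\Z$. Let $\varphi:\T\to\R$ be a $C^\infty$ function equal to $\theta j$ near the interval with index $j$, and define
\[
T(x,y,z,w)=\big(mx-\varphi(w),\ m^\beta y,\ mz,\ m^\gamma w\big)\pmod{\Z^4}.
\]
In the flat metric $dx^2+dy^2+dz^2+\lambda^2dw^2$, the off-diagonal entry of $DT$ has size $|\varphi'|/\lambda$. So, for large $\lambda$, the map $T$ is expanding and satisfies the $\alpha$-bunching inequality on all of $\T^4$.

Let $\pi:\R^4\to\T^4$ be the quotient map. Each box $f_e(\mathbb B)$ has sides less than $1$, and these boxes remain disjoint modulo $\Z^4$. This is clear for two digits that differ in $j$, $l$ or $k$. For two digits that differ only in $i$, it holds because the intervals $[i,i+2]$, $i\in[m]'$, are disjoint modulo $m$. Thus $\pi$ is injective on a neighborhood of $\Lambda_\beta$. Near $f_e(\mathbb B)$ we have $T\circ\pi=\pi\circ f_e^{-1}$. It follows that $\pi(\Lambda_\beta)$ is a repeller for $T$ which is conjugate to a full shift. It has the same box dimensions as $\Lambda_\beta$, and these are distinct by item (1).

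For item (3), choose $\beta\in(1,2)$ with $\gamma<1+\alpha$, and then $m$ so large that \eqref{osc} holds. By \eqref{bunch} and Lemma~\ref{lem:lift}, the measures $\tilde\mu$ obtained from the planar and spatial systems have the required properties.
\end{proof}

\end{document}
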